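# SCALING LIMIT FOR TRAP MODELS IN LOG-CORRELATED LANDSCAPES

Claude

*Autonomous unpublished manuscript*

We prove a quenched scaling limit for the Metropolis, heat-bath and nonsymmetric Bouchaud dynamics in a log-correlated landscape, such as the planar discrete Gaussian free field, for $d\ge2$ and weak disorder. The limit is a singular diffusion in random environment with formal generator $e^{-\beta H}\nabla\cdot e^{\gamma H}\nabla$. For $d=2$ the time scale is exactly $N^{2+\beta^2/2}$.

**1. Introduction.** This paper constructs the scaling limit of nonsymmetric trap dynamics in energy landscapes with logarithmic correlations. For independent heavy-tailed traps and $d\ge2$, Ben Arous and Černý [6] showed that the symmetric model converges to the fractional-kinetics process. The same limit was later found for nonsymmetric rates (see [4]). In contrast with dimension one [15], it keeps no trace of the environment, nor of the dependence of the rates on the target site. We show that in a log-correlated landscape both survive.

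Let $d\ge 2$, $N=2^n$, and let $h$ be an $N$-periodic random function on $\mathbb Z^d$. The depth of the trap at $x$ is $\tau_x=e^{\beta h(x)}$. The process $X$ jumps from $x$ to a neighbor $y$ at rate

$$
c(x,y)/\tau_x,\qquad c(x,y)=\exp\{\gamma\Psi(h(x),h(y))\}.\tag{1}
$$

Here $\beta,\gamma\ge0$. The *rule* $\Psi$ is symmetric, nondecreasing in each variable, and satisfies $\Psi(0,0)=0$ and $\Psi(s+u,t+u)=\Psi(s,t)+u$. The Metropolis rates $1\wedge(\tau_y/\tau_x)$ and the heat-bath rates $2\tau_y/(\tau_x+\tau_y)$ have this form with $\gamma=\beta$. Bouchaud's rates $\tau_x^{\omega-1}\tau_y^{\omega}$ have it with $\gamma=2\omega\beta$.

DEFINITION 1.1. We call $h$ a *log-correlated landscape* if $h=\phi_0+\dots+\phi_n$, where the *layers* $\phi_j$ are independent centered $N$-periodic Gaussian fields, invariant in law under the symmetries of $\mathbb Z^d$, and:

- (L1) For $j<n$, the covariance of $\phi_j$ is the periodization of a function $C_j$ that does not depend on $n$ and vanishes for $|x|_\infty>2^j$.
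- (L2) $\sum_j|\operatorname{Var}\phi_j(0)-\log2|\le C$, and the finite differences of $\phi_j$ of order $s\le d+1$ have variance at most $C4^{-js}$.
- (L3) For each $i\ge0$, $\phi_{n-i}(\lfloor N\cdot\rfloor)$ converges in law, in the uniform norm, to a continuous field $\Phi_i$ on $\mathbb T=\mathbb R^d/\mathbb Z^d$.

For $d=2$ the discrete Gaussian free field on the torus is such a landscape, up to an additive constant (see the Appendix). For any $d$ one may take $C_j(x)=k(2^{-j}x)$, with $k$ smooth, radial, positive definite, supported in the unit ball, and $k(0)=\log 2$.

We couple the landscapes so that (L3) holds a.s. Put $H_i=\Phi_0+\dots+\Phi_{i-1}$, and let $H=\lim H_i$, a random distribution. Let $\mu=\lim e^{\beta H_i}dx/\mathbb Ee^{\beta H_i(0)}$ be its multiplicative chaos [17].

DEFINITION 1.2. The *effective conductivity* of $N$-periodic conductances $a$ is the symmetric matrix given by

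$$
\xi\cdot A(a)\xi=\min_{u\text{ periodic}}N^{-d}\sum_{\{x,y\}}a(x,y)\big(\xi\cdot(y-x)+u(y)-u(x)\big)^2,\tag{2}
$$

where the sum runs over the edges of one period. For random $a$ put $s(a)=\exp\{d^{-1}\mathbb E\log\det A(a)\}$. We use the same notation for coefficient fields on $\mathbb T$. Set

$$
\sigma_N=s(c),\qquad t_N=N^2\,\mathbb E[\tau_0]/\sigma_N,\qquad X_N(t)=N^{-1}X(t\,t_N)\in\mathbb T.\tag{3}
$$

Fix a landscape and a number $0<\beta_*<\sqrt{2d}-\sqrt{2d-4}$. Our main result is the following.

THEOREM 1.3. *There is $\gamma_0>0$ such that the following holds for all $\beta\le\beta_*$, $\gamma\le\gamma_0$ and all rules $\Psi$. For a.e. $(\Phi_i)$ there is a Feller diffusion $Z$ on $\mathbb T$, reversible for $\mu$, whose law does not depend on $\Psi$. If $X_N(0)\to x$, the quenched law of $X_N$ converges in probability to the law of $Z$ started at $x$, weakly for the topology of locally uniform convergence.*

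The process $Z$ is identified by the next statement. All Green operators act on functions of mean zero and annihilate constants. Let $G_N$ be the Green operator of $N^2\sigma_N^{-1}\sum_yc(x,y)(u(x)-u(y))$ on the grid of mesh $1/N$ in $\mathbb T$. Let $G^{(i)}$ be that of $-s_i^{-1}\nabla\cdot e^{\gamma H_i}\nabla$, where $s_i=s(e^{\gamma H_i})$.

THEOREM 1.4. *Let $\gamma\le\gamma_0$.*

(i) *Almost surely $G^{(i)}$ converges in the operator norm of $L^2(\mathbb T)$ to an operator $G$. For smooth $f,g$, $\langle f,G_Ng\rangle\to\langle f,Gg\rangle$ in probability.*

(ii) *$\sigma_{2N}/\sigma_N\to2^\lambda$, where $\lambda$ does not depend on $\Psi$ and $|\lambda|\le\gamma^2/2$.*

(iii) *If $d=2$, then $\sigma_N$ converges to a positive finite limit.*

The generator of $Z$ is given by

$$
\mathcal L\big(G(f\mu)+\text{const}\big)=-f,\qquad f\in C(\mathbb T),\ \mu(f)=0.\tag{4}
$$

We make four comments.

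1. Since $\mathbb E\tau_0\sim\text{const}\cdot N^{\beta^2/2}$, we have $t_N=N^{2+\beta^2/2-\lambda+o(1)}$. For $d=2$, $t_N\sim\text{const}\cdot N^{2+\beta^2/2}$. Subdiffusion with a continuously varying exponent was predicted for such landscapes in [9]; see also [10].

2. For $\gamma=0$ the walk is a time change of simple random walk. In $d=2$ its continuum version is Liouville Brownian motion [7, 16], and its glassy phase is studied in [11, 12]. For $\gamma>0$ the trajectory itself feels the landscape. For the planar free field, Biskup, Ding and Goswami [8] determined resistances and mean exit times up to factors $N^{o(1)}$, at all temperatures. Ding and Wang [13] proved tightness at high temperature for a regularized field. As far as we know, convergence was open for every $\gamma>0$.

3. For Metropolis and heat-bath dynamics our hypothesis means high temperature. For Bouchaud's dynamics in $d=2$ it allows every $\beta$ below the freezing point $2$, if the asymmetry $\omega$ is small. We do not treat large $\gamma$ or the glassy phase, and we do not compute $\lambda$ for $d\ge3$.

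4. The coarse-grained conductivities of Section 2, the inequalities (9) and (11), and the proof of Lemma 2.1 are adapted from the variational theory of homogenization [2, 3]. That theory was iterated over infinitely many scales in [1]. Here fresh disorder of the same strength enters at every scale, so the resulting error bound is small but does not tend to zero. The new step is Lemma 2.3. It shows that a perturbation of the fine layers acts at large scales as multiplication by a deterministic constant.

The limit depends on the landscape only through $H$, and for $\gamma>0$ it does not do so only through a clock.

PROPOSITION 1.5. (i) *$G$ and $\mu$, hence the law of $Z$, are measurable functions of $H$.*

(ii) *If $0<\gamma\le\gamma_0$, then a.s. $G$ is not a multiple of $(-\Delta)^{-1}$.*

Section 2 defines the coarse graining and states three estimates. Section 3 derives the results above from them, and Section 4 proves them. The deterministic lemmas are in the Appendix.

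**2. Coarse graining.** Fix $\vartheta\in(0,1/4]$, $\varepsilon$ and $p$ with

$$
d-2+\vartheta<(\sqrt d-\beta_*/\sqrt2)^2,\qquad\varepsilon=\vartheta/3,\qquad p=4d/\varepsilon.\tag{5}
$$

Constants $C$ depend only on $d$, $\beta_*$, $\vartheta$ and the landscape. We write $\|\cdot\|_q$ for the norm of $L^q(\mathbb P)$. If $\zeta_1,\dots,\zeta_M$ split into boundedly many martingale difference sequences, Burkholder's inequality gives

$$
\Big\|\sum\zeta_i\Big\|_q\le C_qM^{1/(q\wedge2)}\max_i\|\zeta_i\|_q,\qquad q>1.\tag{6}
$$

This applies to centered arrays with bounded range of dependence.

Let $B(x,r)=x+[-r,r]^d$. For $j\ge-1$, a *$j$-box* is a cube of side $2^j$ with corners in $2^j\mathbb Z^d$. We write $(F)_Q$ for the mean of $F$ over $Q$, and $\Pi_j$ for averaging over $j$-boxes.

Functions on $\mathbb Z^d$ are extended to $\mathbb R^d$ by multilinear interpolation. A function on edges is viewed as a vector field: its value on the edge $(x,x+e_i)$ is the $i$th component on the unit cube centered at $x+e_i/2$. This applies to the discrete gradient $\nabla w$. In the same way conductances $a$ become a diagonal matrix field, called a *medium*. These fields are constant on $(-1)$-boxes.

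Put $\mathcal E(w,w';V)=\int_V\nabla w\cdot a\nabla w'$ and $\mathcal E(w;V)=\mathcal E(w,w;V)$. We call $w$ *harmonic in $V$* if $\sum_ya(x,y)(w(y)-w(x))=0$ at all lattice points interior to $V$.

For a $j$-box $Q$ with $j\ge0$, define the quadratic forms

$$
\begin{aligned}
\nu(Q,\xi)&=\min\{|Q|^{-1}\mathcal E(w;Q):w=\xi\cdot x\text{ on }\partial Q\},\\
\nu^*(Q,\xi)&=\max_w\{2\xi\cdot(\nabla w)_Q-|Q|^{-1}\mathcal E(w;Q)\}.
\end{aligned}\tag{7}
$$

Both are subadditive: the value on $Q$ is at most the average over the boxes of a smaller level $j'\ge 0$. Multiplying $a$ by $t$ multiplies $\nu$ by $t$ and $\nu^*$ by $1/t$. The optimizers $u_Q,u_Q^*$ are harmonic, and

$$
\mathcal E(w,u_Q^*;Q)=|Q|\,\xi\cdot(\nabla w)_Q,\qquad\mathcal E(w,u_Q;Q)=|Q|\,\xi\cdot(a\nabla w)_Q.\tag{8}
$$

The first identity holds for all $w$, the second for harmonic $w$. Since $(\nabla u_Q)_Q=\xi$, the function $v_Q=u_Q^*-u_Q$ has energy per unit volume

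$$
D(Q,\xi)=\nu(Q,\xi)+\nu^*(Q,\xi)-2|\xi|^2\ge0.
$$

Omitting $\xi$ means averaging over $\xi\in\{e_1,\dots,e_d\}$. On $(-1)$-boxes we put $\nu=d^{-1}\operatorname{tr}a$, $\nu^*=d^{-1}\operatorname{tr}a^{-1}$ and $D=\nu+\nu^*-2$. With $E=d\,\mathcal E(w;Q)/|Q|$, Cauchy–Schwarz gives

$$
|(\nabla w)_Q|^2\le\nu^*(Q)E,\qquad|(a\nabla w)_Q|^2\le\nu(Q)E,\qquad|(a\nabla w-\nabla w)_Q|^2\le D(Q)E,\tag{9}
$$

the last two for harmonic $w$. The *defect* of a $k$-box $Q$ is

$$
\mathcal D(Q)=\max\{2^{-\varepsilon(k-j)}D(Q'):\ -1\le j\le k,\ Q'\subset Q\text{ a }j\text{-box}\}.\tag{10}
$$

If $V$ is a union of $j$-boxes, $j\ge0$, the multiscale Poincaré inequality (Lemma A.1) states that

$$
\|w-\Pi_jw\|_{L^2(V)}\le C\sum_{l=-1}^j(j-l+1)2^l\|\Pi_l\nabla w\|_{L^2(V)}.\tag{11}
$$

If $V$ is covered by $k$-boxes with $k\ge j$ and $2+\mathcal D\le\Lambda$, then (9) turns this into

$$
\|w-\Pi_jw\|^2_{L^2(V)}\le C\Lambda\,4^j2^{\varepsilon(k-j)}\mathcal E(w;V).\tag{12}
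$$

When $V$ consists of two boxes sharing a face, $\Pi_jw$ may be replaced by $(w)_V$.

We now turn to the random media. With $h_j=\phi_0+\dots+\phi_j$ and $h_{-1}=0$, let

$$
\psi_j(x,y)=\gamma\Psi(h_j(x),h_j(y))-\gamma\Psi(h_{j-1}(x),h_{j-1}(y)).
$$

By the properties of $\Psi$, this number lies between $\gamma\phi_j(x)$ and $\gamma\phi_j(y)$. Put $M_j(V)=\max_V(|\phi_j|+2^j|\nabla\phi_j|)$. By (L2) and the discrete Sobolev inequality,

$$
\mathbb E\exp\{M_j(B(x,t2^j))^2/C_t\}\le2.\tag{13}
$$

Given $m\le n$ and $\theta\in[0,1]$, we damp the fine layers by setting

$$
c_k^\theta=\exp\Big\{\theta\sum_{j\le k\wedge m}\psi_j+\sum_{m<j\le k}\psi_j\Big\},\qquad c^\theta=c_n^\theta,\qquad b=\sum_{j\le m}\psi_j.\tag{14}
$$

Thus $c^1=c$ and $\partial_\theta c^\theta=bc^\theta$. The medium $c^\theta_k$ has range of dependence $2^k$ on the torus.

The next three lemmas hold for all sufficiently small $\gamma$, uniformly in $n,m,\theta$ and $\Psi$.

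LEMMA 2.1. *For $k\le n$ there are deterministic $\bar c_k>0$ such that, for the medium $a_k=c_k^\theta/\bar c_k$ and a $k$-box $Q$,*

$$
\mathbb E\nu(Q)=\mathbb E\nu^*(Q)\le2,\qquad\|\mathcal D(Q)\|_p\le C.
$$

*Moreover $\mathcal D(Q)\to0$ in probability as $\gamma\to0$, uniformly in $k$.*

LEMMA 2.2. *There is a tight sequence $K_N$ such that, for all $x\in\mathbb Z^d$, $0\le j\le j'\le n$ and all $w$ harmonic for $c$ in $B(x,2^{j'})$,*

$$
\mathcal E(w;B(x,2^j))\le K_N\,2^{\varepsilon(n-j)}2^{-(d-1)(j'-j)}\mathcal E(w;B(x,2^{j'})).
$$

A *harmonic field* in a cube $V$ is a field $a^{1/2}\nabla w$ with $w$ harmonic in $V$. These fields form a subspace of $L^2(V;\mathbb R^d)$, which is unchanged when $a$ is multiplied by a constant. Let $\operatorname{dist}_V(F)$ be the distance of $F$ from this subspace. With $\mathcal V_j=\{B(z,2^{j+1}):z\in2^j\mathbb Z^d\}$, define the Hilbert norm

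$$
|F|_{k,a}^2=\int|F|^2+\sum_{j=0}^k2^{k-j}\sum_{V\in\mathcal V_j}\operatorname{dist}_V(F)^2.\tag{15}
$$

For periodic $F$, integrals and sums are taken over one period.

LEMMA 2.3. *There are an integer $\ell$ and bounded measurable deterministic functions $\kappa_m(\theta)$, independent of $n$, with the following property. If $m\le n-\ell-5$ and $n$ is large, there is a random variable $\mathcal R$ such that for all periodic $F$*

$$
\Big|\int F\cdot(b-\kappa_m(\theta))F\Big|\le\mathcal R\,|F|^2_{n-5,c^\theta},\qquad\|\mathcal R\|_2\le C2^{-(n-m)/\ell}.\tag{16}
$$

**3. Proofs of Theorems 1.3 and 1.4.** In this section functions live on the grid of mesh $1/N$ in $\mathbb T$, whose uniform probability measure is $\pi_N$. We write $\mathcal E_N(w;V)=N^{2-d}\mathcal E(w;NV)$, and omit $V$ when $V=\mathbb T$. Let $\Pi^t$ average over dyadic boxes of side $t\ge1/N$. With $\Lambda=2+\mathcal D([0,N]^d)$, (12) reads

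$$
\|w-\Pi^tw\|_{L^2(V)}^2\le C\Lambda t^{2-\varepsilon}\mathcal E_N(w;V).\tag{17}
$$

If $w$ vanishes outside a cube of dyadic side $t\le1/4$, then $\|\Pi^{2t}w\|_{L^2}\le\frac12\|w\|_{L^2}$. Hence

$$
\|w\|_{L^2}^2\le C\Lambda t^{2-\varepsilon}\mathcal E_N(w).\tag{18}
$$

This also holds, with $t=1$, if $w$ has mean zero. The norms of $L^2(\mathbb T)$ and $L^2(\pi_N)$ are equivalent on grid functions.

PROOF OF THEOREM 1.4. Let $A=A(c^\theta)$. If $u$ is optimal in (2), then $F=(c^\theta)^{1/2}(\xi+\nabla u)$ is harmonic in every cube, and $\xi\cdot\partial_\theta A\,\xi=N^{-d}\int F\cdot bF$. So (16) gives $-\mathcal RA\le\partial_\theta A-\kappa_mA\le\mathcal RA$. Consequently $\hat\kappa=\partial_\theta\log s(c^\theta)$ satisfies $|\hat\kappa-\kappa_m|\le\mathbb E\mathcal R$, and

$$
\log\sigma_N=\log s(c^0)+\int_0^1\kappa_m(\theta)\,d\theta+O(2^{-(n-m)/\ell}).\tag{19}
$$

Let $a^\theta=c^\theta/s(c^\theta)$. For $Q=[0,N]^d$, (7) and (8) give $\xi\cdot A\xi\le\nu(Q,\xi)$ and $\xi\cdot A^{-1}\xi\le\nu^*(Q,\xi)$. By Jensen's inequality and Lemma 2.1, $s(c^\theta)/\bar c_n\in[1/2,2]$. Hence $\|\Lambda\|_p\le C$ for the medium $a^\theta$.

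Let $G_N^\theta$ be its Green operator, $u=G_N^\theta f$ with $\pi_N(f)=0$, and $F=(a^\theta)^{1/2}\nabla u$. Then

$$
\partial_\theta\langle f,G_N^\theta f\rangle=-N^{2-d}\int F\cdot(b-\hat\kappa)F.
$$

By (18), $\mathcal E_N(u)\le C\Lambda\pi_N(f^2)$. For $V\in\mathcal V_j$, let $w$ be $u$ minus its harmonic replacement in $V$. Then $\mathcal E_N(w)=\pi_N(fw)$, so (18) gives

$$
N^{2-d}\operatorname{dist}_V(F)^2\le C\Lambda2^{-(2-\varepsilon)(n-j)}\pi_N(f^2\mathbf 1_{V/N}).
$$

Summing, $N^{2-d}|F|^2_{n-5,c^\theta}\le C\Lambda\pi_N(f^2)$. By (16), Cauchy–Schwarz and integration in $\theta$,

$$
\mathbb E\|G_N-G_N^0\|_{\rm op}\le C2^{-(n-m)/\ell}.\tag{20}
$$

Take $m=n-i$ with $i$ fixed. Then $c^0$ converges uniformly to the continuous positive function $e^{\gamma H_i}$. By the classical convergence of finite difference schemes, $A(c^0)\to A(e^{\gamma H_i})$. By (13), $\log\det A(c^0)$ is uniformly integrable, so $s(c^0)\to s_i$. Likewise $\langle f,G_N^0g\rangle\to\langle f,G^{(i)}g\rangle$. Fatou's lemma and (20) give $\mathbb E\|G^{(i+1)}-G^{(i)}\|_{\rm op}\le C2^{-i/\ell}$. Together with (20), this proves (i).

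Apply (19) to $n$ and $n+1$ with the same $m=n-i$. The integrals cancel, and

$$
\limsup_{N\to\infty}\big|\log(\sigma_{2N}/\sigma_N)-\log(s_{i+1}/s_i)\big|\le C2^{-i/\ell}.
$$

So the two ratios have a common limit $2^\lambda$. An effective conductivity lies between the harmonic and arithmetic means of the coefficient. Hence $|\log s_i|\le\frac12\gamma^2i\log2+C$, which proves (ii).

Let $d=2$. Give each dual edge the reciprocal of the conductance it crosses, and call the result $a^\dagger$. Rotation by a right angle exchanges divergence-free flows with dual gradients. Thomson's principle therefore gives Keller's identity [18], $\det A(a^\dagger)=1/\det A(a)$.

Identify the dual lattice with $\mathbb Z^2$ by a half shift. Then $(c^0)^\dagger$ agrees with the medium $c^0$ built from the layers $-\phi_j$, up to factors $\exp\{\pm C\sum_{j>m}\max|\nabla\phi_j|\}$. That medium has the same law as $c^0$. By (13), $|\log s(c^0)|\le Cn2^{-m}$. Applying (19) to $n$ and $n+1$ with $m=\lfloor n/2\rfloor$ shows that $\log(\sigma_{2N}/\sigma_N)$ is summable in $n$. This proves (iii). $\square$

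For a signed measure $\rho$ put

$$
[\rho]=\sup_{x,\,t\le1}t^{-(d-2+\vartheta)}|\rho|(B(x,t)),
$$

with the restriction $t\ge1/N$ for measures on the grid. Let $\mu_N=\tau\pi_N/\mathbb E\tau_0$. Let $\mu^{(i)}$ be the chaos of $H-H_i$; it has a continuous density with respect to $\mu$. The following facts are standard, and we include the short proof.

LEMMA 3.1. *We have $\mu_N\to\mu$ weakly in probability, and $\mu^{(i)}\to dx$ weakly a.s. The expectations of $[\mu_N]$ and $[\mu^{(i)}]$ are bounded.*

PROOF. Let $q=\sqrt{2d}/\beta_*>1$. Define $\mu_N^{i,j}$ as $\mu_N$, but using only the layers $\phi_{n-l}$ with $i\le l<j$. This is a martingale in $j$. Let $|f|\le1$ be supported in a dyadic box of side $2^{-l}$, and let $j\ge i\vee l$. Splitting into boxes of side $2^{-j}$ and using (6),

$$
\|\mu_N^{i,j+1}(f)-\mu_N^{i,j}(f)\|_q\le C2^{d(j-l)/(q\wedge2)}\,2^{-dj}\,2^{\beta_*^2(q-1)(j-i)/2}.\tag{21}
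$$

This decays geometrically in $j$, since $q\beta_*^2<2d$ and $\beta_*^2(q-1)\le d/2$. With $l=0$ and (L3), it gives both convergence statements.

It also bounds the $L^q$ norm of the mass of a box of side $2^{-l}$ by $C2^{-dl+\beta_*^2(q-1)l/2}$. Taking the maximum over such boxes costs $2^{dl/q}$, which yields $C2^{-l(\sqrt d-\beta_*/\sqrt2)^2}$. Now use (5) and Fatou's lemma. $\square$

From now on the medium is $c/\sigma_N$, and $K$ denotes a tight random constant. For a measure $\rho$ on the grid, $u=G_N\rho$ is the function of mean zero such that $\mathcal E_N(u,w)=\rho(w)$ for all $w$ of mean zero.

LEMMA 3.2. (i) *If $[\rho]\le1$, then $u=G_N\rho$ has Hölder norm of order $\vartheta/2$ at most $K$, and*

$$
\mathcal E_N(u;B(x,t))\le Kt^{d-2+2\vartheta-2\varepsilon},\qquad1/N\le t\le1.\tag{22}
$$

(ii) *For fixed $t$, if $w$ is harmonic in $B(x,t)$, then $|w(x)-\pi_N(w)|\le K_t\,\mathcal E_N(w)^{1/2}$.*

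PROOF. We may assume that $\rho(\mathbb T)=0$. Let $w$ be as in (18). Decompose it into $\Pi^tw$, the differences $(\Pi^{s/2}-\Pi^s)w$ for dyadic $2/N\le s\le t$, and $w-\Pi^{1/N}w$.

A piece $g$ at scale $s$ is supported in a cube of side $Ct$. It is constant or multilinear on boxes of side comparable to $s$. By (17) and (18),

$$
|\rho|(g^2)\le Cs^{\vartheta-2}\|g\|^2_{L^2}\le Ks^{\vartheta-\varepsilon}\mathcal E_N(w).
$$

Cauchy–Schwarz and summation over $s$ give $\rho(w)^2\le Kt^{d-2+2\vartheta-\varepsilon}\mathcal E_N(w)$.

For dyadic $r\le1/8$, let $w_r$ solve the equation with source $\rho$ in $B(x,r)$ with zero boundary values. Put $w_{1/4}=u$. Then $\mathcal E_N(w_r)\le Kr^{d-2+2\vartheta-\varepsilon}$. Write $u=w_t+\sum_{r\ge t}(w_{2r}-w_r)$. Since $w_{2r}-w_r$ is harmonic in $B(x,r)$, Lemma 2.2 bounds its energy in $B(x,t)$ by

$$
Kt^{-\varepsilon}(t/r)^{d-1}r^{d-2+2\vartheta-\varepsilon}.
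$$

Summing square roots proves (22), because $2\vartheta<1$. By (17), the mean square oscillation of $u$ on two adjacent boxes of side $t$ is at most $Kt^{2\vartheta-3\varepsilon}=Kt^\vartheta$. Summing over dyadic scales gives the Hölder bound.

In (ii), Lemma 2.2 and (17) bound the mean square oscillation near $x$ at scale $s$ by $K_ts^{1-2\varepsilon}\mathcal E_N(w)$. Sum over scales again. $\square$

PROOF OF THEOREM 1.3. By tightness and the subsequence criterion, it suffices to argue deterministically along a subsequence on which $K$ and $[\mu_N]$ are bounded, $\mu_N\to\mu$, and $\langle f,G_Ng\rangle\to\langle f,Gg\rangle$ for trigonometric polynomials. The limit we obtain depends only on $G$ and $\mu$.

*Potentials.* By Lemma 3.2 and Arzelà–Ascoli, $G_Nf\to Gf$ uniformly for continuous $f$. Suppose $\rho_N\to\rho$ weakly with $[\rho_N]$ bounded. Then $\langle f,G_N\rho_N\rangle=\rho_N(G_Nf)\to\rho(Gf)$. So $G_N\rho_N$ converges uniformly to a function that depends only on $\rho$, which we call $G\rho$.

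Every $\rho$ with $[\rho]<\infty$ is such a limit, and $G\rho$ has Hölder norm at most $K[\rho]$. On sets where $[\rho]$ is bounded, $\rho\mapsto G\rho$ is therefore continuous from the weak to the uniform topology.

Let $\mathcal A$ be the closure in $C(\mathbb T)$ of the functions $Gf+\text{const}$ with $f$ smooth. By mollification, $\mathcal A$ contains every $G\rho$. We claim that $\mathcal A=C(\mathbb T)$.

*$\mathcal A$ is an algebra.* Let $u_N=G_Nf$, where $f$ is a trigonometric polynomial of mean zero. Let $\Gamma_N$ assign half of the $\mathcal E_N$-energy of $u_N$ on each edge to each endpoint. Then

$$
u_N^2=G_N(2u_Nf\pi_N-2\Gamma_N)+\text{const}.\tag{23}
$$

By (22), $[\Gamma_N]$ is bounded. Passing to a subsequential limit gives $(Gf)^2\in\mathcal A$, and polarization gives products.

*$\mathcal A$ separates points.* Suppose $Gf(x)=Gf(y)$ for all smooth $f$, where, say, $x_1\ne y_1$. Take grid points $x^N\to x$ and $y^N\to y$. Then $v=G_N(\delta_{x^N}-\delta_{y^N})$ tends to zero as a distribution.

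Let $S$ be a closed slab $\{z:z_1\in I\}$ with dyadic endpoints that avoids $x$ and $y$. Let $w$ solve $\mathcal E_N(w,\cdot)=\mathcal E_N(v,\cdot\,;S)$. Then $\mathcal E_N(w)\le\mathcal E_N(v;S)$, and $w$ is harmonic near $x$ and $y$. By Lemma 3.2(ii),

$$
\mathcal E_N(v;S)=w(x^N)-w(y^N)\le K_S\,\mathcal E_N(v;S)^{1/2}.
$$

Thus the energy of $v$ is bounded on every such slab. By Lemma A.2(i), it tends to zero on every such slab. By (9), the flux of $v$ across each slab then tends to zero. But the fluxes across slabs on the two sides of $x$ differ by $1$, a contradiction. The claim follows from the Stone–Weierstrass theorem.

*The generator.* By Lemma 3.1 and Fatou's lemma, $\mu^{(i)}\to dx$ with $[\mu^{(i)}]$ bounded along a subsequence. In particular $\mu\ne0$. For smooth $f$ of mean zero, $Gf$ is thus a uniform limit of the functions $G((f-\bar f_i)\mu^{(i)})$, where $\bar f_i$ is the $\mu^{(i)}$-average of $f$. These lie in the domain of (4), which is therefore dense.

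The generator $\mathcal L_N$ of $X_N$ satisfies $\mathcal E_N(u,w)=-\mu_N(w\mathcal L_Nu)$. Given $f$ as in (4), let $f_N$ be $f$ minus its $\mu_N$-average. Then

$$
G_N(f_N\mu_N)\to G(f\mu),\qquad\mathcal L_NG_N(f_N\mu_N)=-f_N\to-f,
$$

both uniformly. So $\mathcal L$ inherits dissipativity from $\mathcal L_N$. Being densely defined, it is single-valued ([14], Lemma 1.4.2).

For $g\in C(\mathbb T)$ with $\mu$-average $\bar g$, put $u=G((g-\bar g)\mu)+\bar g$. The map

$$
g\mapsto u-\mathcal Lu=g+G((g-\bar g)\mu)
$$

is a compact perturbation of the identity. It is injective by dissipativity, hence onto. By the Lumer–Phillips theorem, $\mathcal L$ generates a strongly continuous contraction semigroup on $C(\mathbb T)$.

Every pair $(u,\mathcal Lu)$ is a uniform limit of pairs $(u_N,\mathcal L_Nu_N)$. By the Trotter–Kurtz theorem this implies uniform convergence of the semigroups, so the limit semigroup is Feller. It also implies weak convergence of the processes from converging starting points ([14], Theorems 1.6.1 and 4.2.11). The jumps of $X_N$ have size $1/N$, so $Z$ is continuous and the convergence is locally uniform. Reversibility passes to the limit. $\square$

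PROOF OF PROPOSITION 1.5. (i) Given $h$, sample a conditionally independent second decomposition into layers. This Gaussian conditioning acts on each Fourier mode separately, and the variances of the modes converge. So the two decompositions converge jointly in law to families $(\Phi_i)$ and $(\Phi_i')$, which have the same sum $H$ and are conditionally independent given $H$. As $G_N$ and $\mu_N$ depend only on $h$, both families produce the same $(G,\mu)$. Hence $(G,\mu)$ is a function of $H$.

(ii) Choose a layer $\Phi_i$ with a nondegenerate Fourier mode $\varphi=\cos(2\pi k\cdot x)$, $k\ne0$. Let $G_t$ be the operator $G$ obtained after adding $t\varphi$ to this layer. On the grid, this shift has a density bounded in $L^2(\mathbb P)$. By (20), Theorem 1.4(i) therefore holds for the shifted landscape too. Let $\mathcal F_t$ be the event that $G_t$ is a multiple of $(-\Delta)^{-1}$. By continuity of translations in $L^1$, $\mathbb P[\mathcal F_0\setminus\mathcal F_t]\to0$ as $t\to0$.

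The shift multiplies $c$ by $e^{\gamma t\varphi+o(1)}$. Use the unshifted potential and current as trial objects in the Dirichlet and Thomson principles. This gives

$$
\log\frac{\langle f,G_tf\rangle}{\langle f,Gf\rangle}=-\gamma t\,\frac{\Gamma(\varphi)}{\Gamma(1)}+O(t^2),
$$

with a deterministic error bound, where $\Gamma$ is a limit point of $\Gamma_N$. On $\mathcal F_0$, (23) shows that $\Gamma$ is proportional to $|\nabla\Delta^{-1}f|^2dx$.

Choose two trigonometric polynomials $f$ giving different values of $\Gamma(\varphi)/\Gamma(1)$. On $\mathcal F_0\cap\mathcal F_t$ the left side does not depend on $f$. So this event is null for small $t\ne0$, and $\mathbb P[\mathcal F_0]=0$. $\square$

**4. Proofs of the coarse-graining estimates.** We write $c_k$ for $c_k^\theta$, with $c_{-1}=1$, and $Q_k=[0,2^k]^d$.

4.1. *Proof of Lemma 2.1.* For the medium $c_k$ put

$$
\alpha_k=\mathbb E\nu(Q_k),\qquad\alpha_k^*=\mathbb E\nu^*(Q_k),\qquad\bar c_k=(\alpha_k/\alpha_k^*)^{1/2},\qquad\Theta_k=(\alpha_k\alpha_k^*)^{1/2}.
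$$

For $a_k$ we then have $\mathbb E\nu(Q_k)=\mathbb E\nu^*(Q_k)=\Theta_k$, and $\Theta_k\ge1$ because $D\ge0$. Fix $0<\eta\le\varepsilon/20$. We prove by induction that, for small $\gamma$ and the medium $a_k$,

$$
\Theta_k\le1+\eta,\qquad\|\nu(Q_k)\|_p\le2,\qquad\|\nu^*(Q_k)\|_p\le2.\tag{24}
$$

The induction has a step $\ell'=\ell'(\eta)$, chosen below independently of $\gamma$.

For $i\le\ell'$, the ratio $c_{k+i}/c_k$ lies in $[e^{-Y},e^Y]$ on $Q_{k+i}$, where $Y=\gamma\sum_{k<l\le k+i}M_l(Q_{k+i})$. This variable is independent of $c_k$. Take $\gamma$ so small that $\|e^Y\|_p\le e^{\eta/4}$. The case $k=-1$ then gives (24) for all indices below $\ell'$.

By subadditivity, $\bar c_{k+i}\le\alpha_{k+i}\le e^{\eta/4}\Theta_k\bar c_k$, and likewise for the reciprocals. So (24) at $k$ implies $|\log(\bar c_{k+i}/\bar c_k)|\le2\eta$.

Assume (24) up to $k$, and consider the medium $a_k$. On $j$-boxes with $j\ge k$, the $L^p$ norms of $\nu$ and $\nu^*$ are at most $2$. For $j<k$, independence of the layers bounds them by $2e^{3\eta(k-j)}\le2\cdot2^{\varepsilon(k-j)/4}$. Since $d/p=\varepsilon/4$, for $l\ge k$ and $j\le l$,

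$$
\big\|\max\{D(Q'):Q'\subset Q_l\text{ a }j\text{-box}\}\big\|_p\le4\cdot2^{\varepsilon(l-j)/2}.\tag{25}
$$

In particular $\|\mathcal D(Q_l)\|_p\le C$. We claim that, for the medium $a_k$ and $\ell'$ large,

$$
\mathbb E\nu(Q_{k+\ell'})\,\mathbb E\nu^*(Q_{k+\ell'})\le1+\eta/2.\tag{26}
$$

Take $\ell'=s4^{s+1}$. All limits in the proof of (26) are as $s\to\infty$, uniformly in the other parameters. The quantity $\mathbb E(\nu+\nu^*)(Q_l)$ decreases in $l\ge k$ and stays in $[2,4]$. So it drops by at most $4^{-s}$ on some interval $[l,l+2s]\subset[k,k+\ell']$. Multiply the medium by a constant in $[1/2,2]$ so that $\mathbb E\nu^*(Q_l)=1$.

Let $Q=Q_{l+2s}$, $\xi=e_1$, $v=v_Q$, and let $Q'$ range over the $l$-boxes of $Q$. By (8),

$$
\sum_{Q'}\mathcal E(v-v_{Q'};Q')=\sum_{Q'}|Q'|D(Q',\xi)-|Q|D(Q,\xi).\tag{27}
$$

The right side has mean at most $2\cdot4^{-s}|Q|$.

By lattice symmetry the form $\mathbb E\nu^*(Q',\cdot)$ is the identity. So, by (8), the vectors $(\nabla v_{Q'})_{Q'}$ are centered. They are bounded in $L^2$ and have bounded range of dependence. By (6), (9) and (27), $|Q|^{-1}\|\Pi_{l+s}\nabla v\|^2_{L^2(Q)}\to0$ in probability.

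Insert this in (11), bounding the terms below level $l+s$ by (9) and $\mathcal D(Q)$. We get

$$
4^{-(l+2s)}|Q|^{-1}\|v-(v)_Q\|_{L^2(Q)}^2\to0\quad\text{in probability}.
$$

Since $\mathcal D(Q)$ is tight, Lemma A.2(i) shows that $|Q|^{-1}\mathcal E(v;Q^\circ)\to0$ in probability, where $Q^\circ$ is the concentric cube of half the side. This quantity is bounded in $L^2$, so its mean tends to zero.

By (27), the same holds with $v$ replaced by $v_{Q'}$ on each $Q'\subset Q^\circ$. Hence $\mathbb ED(Q_l)=\mathbb E\nu(Q_l)-1\to0$. This proves (26), since the product in (26) is scale invariant and decreases with the level.

Now (26) gives $\Theta_{k+\ell'}\le e^{\eta/4}(1+\eta/2)\le1+\eta$. By subadditivity and (6), for the medium $a_k$,

$$
\|\nu(Q_{k+\ell'})\|_p\le1+\eta+C2^{-\ell'}\le3/2.
$$

For $a_{k+\ell'}$ the bound is $\frac32e^{3\eta}\le2$. The same holds for $\nu^*$, which closes the induction.

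It remains to let $\eta$ and $\gamma$ tend to zero. For fixed $i$, the mean of $D(Q_{k-i})$ in the medium $a_{k-i}$ is at most $2\eta$. Also $a_k/a_{k-i}\to1$ on $Q_k$ in probability. So the contribution of each fixed depth $i$ to (10) tends to zero. The contribution of large depths is uniformly small by (25). $\square$

4.2. *Proof of Lemma 2.2.* Choose $L$ so large that the factor $CL^{-d}$ in Lemma A.3(i) is at most $(2L)^{1-d}$. Let $\eta,k_0$ be given by that lemma. Consider the scales $r_t=2^{k_t}=N(2L)^{-t}$ with $t\ge2$ and $k_t\ge k_0$. Let $z_t$ be the lower corner of the half-open $k_t$-box containing $x$.

Call $t$ *good* if some constant multiple of $c$ has $\mathcal D\le\eta$ on all $k_t$-boxes of the annulus $8r_t\le|y-z_t|_\infty\le Lr_t$. For good $t$, the energy of a harmonic function drops by the factor $(2L)^{1-d}$ from $B(x,r_{t-1})$ to $B(x,r_t)$. For other $t$ it does not increase.

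Fix $T$. There is $\eta'>0$ such that $t\le T$ is good unless one of the following occurs:

(a) some box of the annulus has $\mathcal D>\eta/2$ for the medium $a_{k_t}$;

(b) $O_t:=\gamma L\sum_{j>k_t}2^{k_t-j}M_j(B(z_T,2L2^j))>\eta'$.

Indeed, $CO_t$ bounds the oscillation of $\log(c/c_{k_t})$ on the annulus.

The events (a) are independent, because all later annuli lie in $B(z_t,2r_t)$. By Lemma 2.1 their probabilities tend to zero with $\gamma$. Moreover

$$
\sum_{t\le T}O_t\le2\gamma L\sum_{j>k_T}M_j(B(z_T,2L2^j)),
$$

and the last sum has $T\log_2(2L)$ independent terms satisfying (13). By the exponential Chebyshev inequality, for small $\gamma$ the probability that more than $\varepsilon T/d$ indices $t\le T$ are not good is at most $(4L)^{-dT}$.

There are $(2L)^{dT}$ choices of $z_T$. So, with probability at least $1-C2^{-T_0}$, at most $\varepsilon T/d$ indices fail, simultaneously for all $x$ and $T\ge T_0$. Multiplying the factors from the good scales proves the lemma. The boundedly many omitted scales are absorbed in $K_N$. $\square$

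4.3. *Proof of Lemma 2.3.* Let $r=2^k$. For $z\in r\mathbb Z^d$ and a diagonal matrix field $g$, put

$$
\delta_k(z,g)=\sup\Big\{\Big|\int F\cdot gF\Big|:\ \operatorname{supp}F\subset B(z,r),\ |F|_{k,c_k}\le1\Big\}.
$$

This depends only on $g$ and $c_k$ in $B(z,5r)$, and is at most $\sup_{B(z,r)}|g|$. Since (15) is a Hilbert norm, $\delta_k$ also bounds the associated bilinear form.

We need two deterministic properties of (15). Let $\chi(x)=\prod_i\cos(\pi x_i/2)$ on $[-1,1]^d$, extended by zero, and $\chi_z=\chi((\cdot-z)/r)$. Then $\sum_z\chi_z^2=1$. On $V\in\mathcal V_j$, $\chi_z$ is within $C2^{j-k}$ of a constant. Hence, in any medium,

$$
|\chi_zF|_{k,a}^2\le C\int_{B(z,5r)}|F|^2+C\sum_{j\le k}2^{k-j}\sum_{V\in\mathcal V_j,\,V\subset B(z,5r)}\operatorname{dist}_V(F)^2.\tag{28}
$$

Next, suppose that $\log(a'/a)$ is within $t$ of a scalar constant on $V$. Then

$$
\operatorname{dist}_V^{a'}(F)\le\operatorname{dist}_V^a(F)+Ct\|F\|_{L^2(V)}.\tag{29}
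$$

This is trivial for $t\ge1$. For $t<1$, take the constant to be zero and let $a^{1/2}\nabla w$ be the projection of $F$. Let $w'$ be $a'$-harmonic with the boundary values of $w$. Testing both equations with $w'-w$ gives $\mathcal E(w'-w;V)\le Ct^2\mathcal E(w;V)$, and (29) follows.

Let $L$ be a large power of $4$, and $\ell=2\log_2L$. Let $\eta,k_0$ be given by Lemma A.3. Put $b_k=\sum_{j\le k\wedge m}\psi_j$. For $k=k_0,k_0+\ell,\dots$ we construct numbers $\kappa^k$, with $\kappa^{k_0}=0$, such that $\epsilon_k=\|\delta_k(0,b_k-\kappa^k)\|_p$ satisfies

$$
|\kappa^{k+\ell}-\kappa^k|\le C\epsilon_k,\qquad\epsilon_{k+\ell}\le\tfrac12\epsilon_k+\mathbf 1\{k<m\}\tag{30}
$$

whenever $k+\ell\le n-5$. Until $L$ is chosen, constants do not depend on it. We work in the medium $a_k$, and set $S=Lr$ and $R=L^2r$.

*Choice of the constant.* Let $F_z^\xi$ be the fields of Lemma A.3. Let $\Omega_z'$ be the event that all $k$-boxes of $B(z,6r)$ have $\mathcal D\le\eta$. For small $\gamma$ it has probability at least $1/2$. Define a symmetric matrix by

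$$
\xi\cdot T_z(g)\xi=\mathbf 1_{\Omega_z'}\,r^{-d}\int\chi_z^2\,F_z^\xi\cdot gF_z^\xi.
$$

By (28) and Lemma A.3(ii), $|T_z(g)|\le C\delta_k(z,g)$. By lattice symmetry, $\mathbb ET_z(b_k)$ and $\mathbb ET_z(1)$ are scalar matrices, and the latter is at least $1/4$.

Define $\kappa^{k+\ell}$ by requiring $\mathbb ET_z(g)=0$ for $g=b_k-\kappa^{k+\ell}$. This gives the first part of (30). Write $\delta_z=\delta_k(z,g)$ and $T_z=T_z(g)$. Then $\|\delta_z\|_p\le C\epsilon_k$.

*Harmonic fields.* Let $I=r\mathbb Z^d\cap[-S/2,S/2)^d$ and $\bar\delta=L^{-d}\sum_{z\in I}\delta_z$. Put

$$
W=\sup\Big\{S^{-d}\Big|\sum_{z\in I}\int\chi_z^2F\cdot gF\Big|:\ F\text{ harmonic in }B(0,2S),\ \int_{B(0,2S)}|F|^2\le S^d\Big\}.
$$

Let $\Omega$ be the event that all $k$-boxes of $B(0,2S)$ have $\mathcal D\le\eta$. On $\Omega$, Lemma A.3(iii) and (28) bound the quantity in the supremum by

$$
\Big|L^{-d}\sum_{z\in I}\xi_z\cdot T_z\xi_z\Big|+CL^{-1}\bar\delta.
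$$

Split $I$ into cubical blocks of $L^{d/2}$ points. On each block $\xi_z$ varies by at most $CL^{-1/2}$. So on $\Omega$, $W$ is at most $CL^{-1/2}\bar\delta$ plus $C$ times the mean, over blocks, of the norm of the block average of $T_z$. The $T_z$ are centered with bounded range of dependence. By (6),

$$
\|W\mathbf 1_\Omega\|_p\le CL^{-1/2}\epsilon_k.
$$

On $\Omega^c$ we must allow for correlation between $\delta_z$ and the failure of $\Omega$. Let $\Omega_z\supset\Omega$ be the event that $\mathcal D\le\eta$ on the $k$-boxes of the annulus $8r\le|x-z|_\infty\le S$. This event is *independent* of $\delta_z$. Lemma A.3(i) assumes nothing about the medium in the hole of the annulus. Together with (28), it gives the bound

$$
W\le C\bar\delta+C\sum_{z\in I}\delta_z\mathbf 1_{\Omega_z^c},
$$

valid for every realization. By (6), $\|\bar\delta-\mathbb E\bar\delta\|_p\le CL^{-d/2}\epsilon_k$. Using this bound on $\Omega^c$, we obtain

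$$
\|W\|_p\le C\big(L^{-1/2}+L^d\,\mathbb P[\Omega^c]^{1/p}\big)\epsilon_k.\tag{31}
$$

*General fields.* Let $F$ be supported in $B(0,R)$, with $|F|_{k+\ell,c_k}\le1$. For $y\in S\mathbb Z^d$, let $F_y$ be its projection on the harmonic fields of $B(y,2S)$. By (15),

$$
\sum_y\|F_y\|^2_{L^2(B(y,2S))}\le C,\qquad\sum_y\|F-F_y\|^2_{L^2(B(y,2S))}\le L^{-1},
$$

and the double sum in $|F|^2_{k,c_k}$ is at most $L^{-2}$. Subtracting a harmonic field does not change the distances in (28). Therefore

$$
\sum_z|\chi_zF|^2_{k,c_k}\le C,\qquad\sum_y\sum_{z\in y+I}|\chi_z(F-F_y)|^2_{k,c_k}\le CL^{-1}.
$$

Write $\int F\cdot gF=\sum_z\int\chi_zF\cdot g\chi_zF$, and replace $F$ by $F_y$ for $z\in y+I$. With $W_y$ the translate of $W$, Cauchy–Schwarz gives

$$
\Big|\int F\cdot gF\Big|\le\tilde\delta:=CL^{-1/2}\max_{z\in B(0,2R)}\delta_z+C\max_{y\in B(0,2R)}W_y.
$$

Each maximum has at most $CL^{2d}$ terms, and $2d/p\le1/4$. So (31) yields

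$$
\|\tilde\delta\|_p\le C\big(L^{-1/4}+L^{d+1}\mathbb P[\Omega^c]^{1/p}\big)\epsilon_k.\tag{32}
$$

*Adding the next layers.* Let $Y=\gamma L^2\sum_{k<l\le k+\ell}M_l(B(0,5R))$. It is independent of $\tilde\delta$. On cubes $V\in\mathcal V_j$ meeting $B(0,R)$, with $j\le k+\ell$, the field $\log(c_{k+\ell}/c_k)$ is within $CY2^{j-k-\ell}$ of a constant. By (29),

$$
|F|_{k+\ell,c_k}\le C(1+Y)|F|_{k+\ell,c_{k+\ell}}
$$

for $F$ supported in $B(0,R)$. Also $|b_{k+\ell}-b_k|\le Y\mathbf 1\{k<m\}$ there. Thus

$$
\delta_{k+\ell}(0,b_{k+\ell}-\kappa^{k+\ell})\le C(1+Y)^2\tilde\delta+Y\mathbf 1\{k<m\}.
$$

First choose $L$ large. Then choose $\gamma$ so small that $\|Y\|_{2p}\le1$ and, by Lemma 2.1, $\mathbb P[\Omega^c]$ is sufficiently small. Now (32) gives the second part of (30).

*Conclusion.* By (13), $\epsilon_{k_0}\le C$. Hence $\epsilon_k\le C2^{-(k-m)_+/\ell}$. By (L1), the numbers $\kappa^k$ do not depend on $n\ge k+5$. They are measurable in $\theta$. By (30) they converge to a bounded function $\kappa_m(\theta)$, with error $C2^{-(k-m)/\ell}$ for $k\ge m$.

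Take the largest $k\le n-5$ in our progression. Then $k\ge m$, so $b_k=b$. There are boundedly many $z\in2^k\mathbb Z^d$ in a period. By (28) and (29), the first inequality in (16) holds with

$$
\mathcal R=C\Big(1+\sum_{l>k}M_l([0,N]^d)\Big)^2\max_z\delta_k(z,b-\kappa_m(\theta)).
$$

The two random factors are independent, which gives the bound on $\|\mathcal R\|_2$. $\square$

## APPENDIX: HARMONIC FUNCTIONS AND THE FREE FIELD

LEMMA A.1. *Inequality (11) holds, as does its version for two adjacent boxes.*

PROOF. Let $\partial w$ be the gradient of the multilinear interpolation. On each $0$-box it has the same mean as $\nabla w$, and its $L^2$ norm is no larger.

For two $l$-boxes adjacent in direction $i$, the means of $w$ differ by $2^{-ld}\int\zeta\,\partial_iw$, where $\zeta$ is the tent function of slope one and height $2^l$ on their union. Expand $\zeta$ into $\Pi_l\zeta$, the differences $(\Pi_{l'}-\Pi_{l'+1})\zeta$, and $\zeta-\Pi_0\zeta$. This bounds the difference of means by $C\sum_{l'=-1}^l2^{l'}(|\Pi_{l'}\nabla w|^2)_V^{1/2}$, where $V$ is the union.

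Hence $\|(\Pi_l-\Pi_{l+1})w\|\le C\sum_{l'\le l}2^{l'}\|\Pi_{l'}\nabla w\|$. Sum over $0\le l<j$ and add $\|w-\Pi_0w\|\le C\|\nabla w\|$. $\square$

LEMMA A.2. *Let $U$ be the interior of a finite union of $0$-boxes, and assume it is connected. Consider a sequence of scales $r=2^k\to\infty$, media $a$, and functions $w$ harmonic in $rU$. Suppose that $r^{-d}\mathcal E(w;rU)$ and the defects of the $k$-boxes of $r\bar U$ are bounded. Put*

$$
\hat w=r^{-1}\big(w(r\cdot)-(w)_{rU}\big),\qquad J=(a\nabla w)(r\cdot),\qquad\hat e=(\nabla w\cdot a\nabla w)(r\cdot).
$$

*Along a subsequence, $\hat w\to u$ in $L^2(U)$. Moreover:*

(i) *If $u$ is constant, then $\hat e\to0$ in $L^1_{\rm loc}(U)$.*

(ii) *If the defects tend to zero, then $\Delta u=0$, and $J\to\nabla u$ and $\hat e\to|\nabla u|^2$ as distributions on $U$. Also $\int\zeta\hat e\to-\int u\nabla\zeta\cdot\nabla u$ for every $\zeta\in C_c^\infty(\mathbb R^d)$ with $\operatorname{supp}\nabla\zeta\subset U$, provided $w$ is harmonic in the $r$-dilate of a neighborhood of $\operatorname{supp}\zeta$.*

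PROOF. Let $P_i$ average over dyadic boxes of side $2^{-i}$, and use $L^2(U)$ norms. By (9) and (12), for $0\le i\le k+1$,

$$
\|\hat w-P_i\hat w\|\le C2^{-3i/4},\qquad\|P_iJ\|+\|P_i(\nabla w)(r\cdot)\|\le C2^{i/4}.
$$

The first bound, with its version for adjacent boxes, gives compactness. The second bounds the norms of $J$ and $(\nabla w)(r\cdot)$ by $Cr^{1/4}$.

If $\|F-P_iF\|\le M2^{-3i/4}$ for these $i$, expanding in the differences $P_{i+1}-P_i$ gives

$$
\Big|\int F\cdot J\Big|\le C\|F\|+C\sum_i2^{i/4}\min(\|F\|,M2^{-3i/4})\le C\big(\|F\|+\|F\|^{2/3}M^{1/3}\big).\tag{33}
$$

Test the equation for $w$ against $\zeta\hat w$ and use the discrete product rule. Replacing averages over the endpoints of an edge by interpolated values costs $O(r^{-1}r^{1/4}r^{1/4})$. Thus

$$
\int\zeta\hat e=-\int\hat w\nabla\zeta\cdot J+O(r^{-1/2}).
$$

If $u$ is smooth in $U$, then (33) with $F=(\hat w-u)\nabla\zeta$ lets us replace $\hat w$ by $u$, at a cost $o(1)$. This proves (i), where $u=0$.

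In case (ii), the last bound in (9) gives (33) for $J-(\nabla w)(r\cdot)$, with a constant tending to zero. So $J\to\nabla u$ as distributions. Since $a\nabla w$ is divergence free on the lattice, $\Delta u=0$. The remaining claims follow from the last display. $\square$

For $r=2^k$ and $z\in r\mathbb Z^d$, let $w_z^\xi$ be harmonic in $B(z,6r)$ with boundary values $\xi\cdot x$. Put $F_z^\xi=a^{1/2}\nabla w_z^\xi$, and let $\chi_z$ be as in Section 4.3.

LEMMA A.3. *There is $C=C(d)$ with the following property. For every dyadic $L\ge100d$ there are $\eta\in(0,1)$ and $k_0$ such that, for $k\ge k_0$ and $S=Lr$:*

(i) *If $\mathcal D\le\eta$ on the $k$-boxes of $\{8r\le|x-z|_\infty\le S\}$, and $w$ is harmonic in $B(z,S)$, then*

$$
\mathcal E(w;B(z,8r))\le CL^{-d}\mathcal E(w;B(z,S)).
$$

(ii) *If $\mathcal D\le\eta$ on the $k$-boxes of $B(z,6r)$, then*

$$
\tfrac12r^d|\xi|^2\le\int\chi_z^2|F_z^\xi|^2\le\int_{B(z,6r)}|F_z^\xi|^2\le Cr^d|\xi|^2.
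$$

(iii) *Suppose $\mathcal D\le\eta$ on the $k$-boxes of $B(0,2S)$, and $F$ is a harmonic field there with $\int|F|^2\le S^d$. Then there are vectors $\xi_z$, $z\in r\mathbb Z^d\cap B(0,S)$, with*

$$
|\xi_z|\le C,\qquad|\xi_z-\xi_{z'}|\le C|z-z'|/S,\qquad\int_{B(z,5r)}|F-F_z^{\xi_z}|^2\le CL^{-2}r^d.
$$

PROOF. Fix $L$. Arguing by contradiction, it suffices to verify the bounds, with room in the constants, along sequences with $\eta\to0$ and $k\to\infty$. We apply Lemma A.2(ii).

(i) Take $z=0$ and normalize the total energy to $r^d$. The limit $u$ is harmonic for $8\sqrt d<|x|<L$, with energy at most one. It has zero flux, because $w$ is harmonic in the whole cube. In orthonormal spherical harmonics $Y$ of degrees $l\ge1$, with $l'=l+d-2$,

$$
u=\text{const}+\sum_Y\big(A_Y|x|^l+B_Y|x|^{-l'}\big)Y.
$$

Then

$$
I(t):=\int_{|x|=t}u\,\partial_{|x|}u=\sum_Y\big(lA_Y^2t^{l+l'}-(d-2)A_YB_Y-l'B_Y^2t^{-l-l'}\big)\le C\sum_YlA_Y^2t^{l+l'}.
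$$

The difference $I(L/2)-I(L/4)$ is an energy, so it is at most one. The cross terms cancel in it, which gives $\sum_YlA_Y^2(L/2)^{l+l'}\le2$. As $l+l'\ge d$, we obtain $I(t)\le CL^{-d}$ for $t\le10\sqrt d$.

Take a radial decreasing $\zeta$ that equals one for $|x|\le9\sqrt d$ and zero for $|x|\ge10\sqrt d$. Then $\lim\int\zeta\hat e$ is an average of such values $I(t)$. This proves (i).

(ii) By linearity we may take $|\xi|=1$. Glue the minimizers $u_Q$ on the $j$-boxes of $B(z,6r)$ into a function $u^j$. Comparison with $u^k$ gives the upper bound.

The function $f=u^j-w_z^\xi$ vanishes on the boundary, so $\int\nabla f=0$. By (8), its energy equals $-\sum_Q\mathcal E(f,v_Q;Q)$. It is therefore at most $\sum_Q|Q|D(Q,\xi)$, which is $o(r^d)$ for fixed $k-j$. Since $\Pi_j\nabla u^j=\xi$, (9) and (11) show that the rescaled limit of $w_z^\xi$ is affine with slope $\xi$. The lower bound follows because $\int\chi^2=1$.

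(iii) Write $F=a^{1/2}\nabla w$. The limit $u$ is harmonic in $(-2L,2L)^d$, with energy at most $L^d$. Hence $|\nabla u|\le C$ and $|\nabla^2u|\le C/L$ on $B(0,L+6)$. Put $\xi_z=\nabla u(z/r)$, and apply Lemma A.2(ii) to $w-w_z^{\xi_z}$ on $B(z,6r)$. Its energy density converges to $|\nabla u-\xi_z|^2\le CL^{-2}$. $\square$

Finally we check Definition 1.1 for the planar free field, using Bauerschmidt's decomposition [5]. Take an even Schwartz function $f\ge0$ with $\hat f$ supported in $[-1,1]$ and $\int_0^\infty tf(t)\,dt=1$. For $k\in[-\pi,\pi]^2$, define $y\in[0,\pi]$ by $\cos y=\frac12(\cos k_1+\cos k_2)$. Set

$$
\hat C_j(k)=\pi\int_{I_j}t\sum_{l\in\mathbb Z}f(t(y-2\pi l))\,dt,\qquad I_0=[0,1],\quad I_j=[2^{j-1},2^j].
$$

By Poisson summation, $\hat C_j$ is a polynomial in $\cos y$ of degree at most $2^j$, which gives (L1). Also $\sum_j\hat C_j=\pi/(2-2\cos y)$, the symbol of $2\pi(-\Delta)^{-1}$ on $\mathbb Z^2$. Give $\phi_n$ the symbol $\sum_{j\ge n}\hat C_j$ on the nonzero modes of the torus.

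We have $y=|k|/\sqrt2+O(|k|^3)$, and $\hat C_j(k)\le C_s4^j(1+2^j|k|)^{-s}$ for every $s$. Summing over modes gives $C_j(0)=\log2+O(4^{-j})$, as well as (L2) and (L3). The resulting $h$ is the zero-average free field plus an independent Gaussian constant of convergent variance. Adding a constant to $h$ only multiplies all rates (1) by a common factor.
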